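\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\pa{\partial}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\G{{\cal G}}
\def\J{{\cal J}}
\def\N{{\cal N}}
\def\cP{{\cal P}}
\def\V{{\cal V}}
\def\W{{\cal W}}
\def\X{{\cal X}}
\def\Y{{\cal Y}}
\def\sg{{\sf g}}
\def\sG{{\sf G}}
\def\sk{{\sf k}}
\def\step#1{\medskip\noindent{\bf #1.}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{\bf Continuation of a Relativistic Dust\\ beyond Shell Crossing, without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We study the Einstein equations for a dust in $3+1$ dimensions, near a
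point where neighboring world lines first meet and the curvature blows up. Clarke and O'Donnell
proposed that the solution should continue with a region, bounded by two caustics, where three
streams of dust pass through each other. We prove that such a continuation exists at every
nondegenerate shell crossing which is analytic in comoving coordinates. No symmetry is assumed,
and the dust may rotate. The extended metric lies in $C^{1,1/3}\cap W^{2,p}$ for all $p<2$, and
all world lines continue as geodesics. The proof unfolds the cusp by means of its middle sheet,
and solves the resulting singular system in spaces of functions holomorphic on sectors.

\section{Introduction}

The Einstein equations for a dust with density $\rho$ and future directed velocity $U$ are
\begin{equation}\label{ED}
G_{\alpha\beta}(g)~=~\rho\,U_\alpha U_\beta\,,\qquad\qquad g(U,U)=-1 .
\end{equation}
The particles move along geodesics, which can focus in finite time. When they focus in a single
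direction, one speaks of a {\it shell crossing}. In comoving coordinates this appears as a
degeneration of the metric. On a neighborhood $\N$ of a point $p_0\in\R^4$, write
$$g=-(e^0)^2+(e^1)^2+(e^2)^2+(e^3)^2,$$
and call $\J$ the determinant of the four 1-forms $e^k$. At a simple zero of $\J$ these forms have a
one-dimensional common kernel. Let $K$ be an analytic vector field which spans this kernel along
$\{\J=0\}$. Our assumptions are as follows.
\begin{itemize}
\item[{\bf (A1)}] {\it The forms $e^k$ and the field $U$ are real analytic on $\N$, and (\ref{ED})
holds where $\J>0$. The Levi-Civita connection forms of the coframe extend analytically to $\N$, and
$\rho\J$ extends to a positive analytic function.}
\item[{\bf (A2)}] {\it At $p_0$ one has $\J=0$, $U\J<0$, $K\J=0$, $K^2\J>0$, and the
two-dimensional surface $\C\doteq\{\J=K\J=0\}$ is spacelike.}
\end{itemize}
Condition {\bf (A2)} holds when the time of crossing has a nondegenerate minimum at $p_0$, see
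Remark~\ref{r:ex}. The scalar curvature equals $\rho$, so the metric has no $C^2$ extension
across $\C$.

The goal of this paper is to extend the solution to the future of $\C$, letting the particles go
through each other. Theorem~\ref{t:main} shows that under {\bf (A1)-(A2)} this is always possible.
Two timelike caustics issue from $\C$, and three streams coexist between them. The Einstein
equations hold with the sum of their stress tensors as a source. The theorem is a local existence
result. We do not treat solutions which are only smooth in comoving coordinates, and we do not prove
uniqueness among all weak continuations.

Section~\ref{s:2} contains the equations for a flow with several streams. In Section~\ref{s:3} we
put the given solution in harmonic coordinates, where its flow has a Whitney cusp, and identify the
wedge that has to be filled. In Section~\ref{s:4} we unfold the cusp and prove the linear
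estimates. Three families of characteristics and two length scales are present: at time $t$ the
wedge has width of order $t$, while the caustics are at a distance of order $t^{3/2}$. The main
point is to find one complex domain which is invariant under all three backward flows. The solution
is constructed in Section~\ref{s:5}. The analytic continuation of the given solution covers the
cusp three times, with a different metric on each sheet and a negative density on the middle one.
We obtain the true metric as a small correction of the {\it alternating sum} of these three metrics.

Shell crossings gave some of the first examples of naked singularities \cite{YSM}. Papapetrou and
Hamoui \cite{PH} continued a degenerate spherical example, in which the shells reverse their order
and only one stream is ever present. The continuation with three streams was proposed on heuristic
grounds by Clarke and O'Donnell \cite{CO}. Its existence and uniqueness, for generic spherically
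symmetric shell crossings, is Conjecture~1.1 in the recent paper of Bick \cite{B}, who constructs
spherical solutions near one prescribed caustic, away from the cusp. Our theorem gives the existence
part in the analytic class, and removes the symmetry assumption. In a different model the particles
stick together. For spherical solutions, weak continuations with a shock were studied by Nolan
\cite{N}, and the formation of a thin shell has now been proved by Smith \cite{S}. We know of no
earlier continuation theorem, in either model, without symmetry. In that case the metric has wave
degrees of freedom, and is unknown in the whole causal future of $\C$.

For the Newtonian multi-stream problem, perturbative expansions are given in \cite{RFH,TC}. For a
sticky gas without gravity and with analytic data, the birth of a singular curve or surface is
analyzed in \cite{BCH,CEH}. We use the device of parameterizing a triply covered region by its
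middle sheet, due to Guckenheimer \cite{Gk} and combined in \cite{BCH} with expansions in the square
root of time. Our weighted norms are adapted from proofs of the Cauchy-Kovalevskaya theorem
\cite{Ca,Wa}. The reduction to wave equations is that of Choquet-Bruhat \cite{CB}.

\section{Equations for a multi-stream flow}\label{s:2}

Let $z=(t,x,y)\in\R\times\R\times\R^2$ be spacetime coordinates. We describe the dust by functions
$X,v,w,m$ of $(t,a,y)$, where the label $a\in\R$ is constant along world lines. The particle
$(t,a,y)$ is located at $x=X(t,a,y)$ and has coordinate velocity $V=(1,v,w)$, while $m\,da\,dy$ is
the element of mass. With $\V\doteq\pa_t+w\cdot\pa_y$, geodesic motion and conservation of mass read
\begin{equation}\label{dust}
\V X=v,\qquad \V(v,w)=F,\qquad \V m=-m\,{\rm div}_y w ,
\end{equation}
where $F^k=(V^k\Gamma^0_{\alpha\beta}-\Gamma^k_{\alpha\beta})V^\alpha V^\beta$. The stress tensor is
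a sum over all streams through a point:
\begin{equation}\label{T}
T^{\alpha\beta}=\sum_{a:\,X(t,a,y)=x}\rho\,U^\alpha U^\beta,\qquad
U={V\over\sqrt{-g(V,V)}}\,,\qquad \rho={m\over |X_a|\,U^0\sqrt{-\det g}}\,.
\end{equation}
We write $\rho_{tot}$ for the sum of the densities.

A {\it multi-stream solution} consists of a Lorentzian metric $g\in C^1\cap W^{2,1}$ and Lipschitz
functions $X,v,w,m$, with $m>0$, $V$ timelike and $X_a\ne0$ a.e., such that (\ref{dust}) and
$G_{\alpha\beta}=T_{\alpha\beta}$ hold almost everywhere. These equations then also hold in
distributions, and all world lines are geodesics. For every test 1-form $\vp$, the
equations (\ref{dust})-(\ref{T}) alone imply
\begin{equation}\label{divT}
\int T^{\alpha\beta}\nabla_\alpha\vp_\beta\,\sqrt{-\det g}\,dz~=~
\int m\,\V\bigl(\vp(U)\bigr)\,dt\,da\,dy~=~0 .
\end{equation}

Set $H_\beta\doteq g^{\gamma\nu}(\pa_\gamma g_{\nu\beta}-\frac12\pa_\beta g_{\gamma\nu})$, so that
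the coordinates are harmonic iff $H=0$. The {\it reduced equations} are
\begin{equation}\label{red}
{\rm Ric}_{\alpha\beta}-\pa_{(\alpha}H_{\beta)}~\equiv~
-\tfrac12 g^{\gamma\nu}\pa_\gamma\pa_\nu g_{\alpha\beta}+N_{\alpha\beta}(g,\pa g)
~=~T_{\alpha\beta}-\tfrac12 g_{\alpha\beta}\,{\rm tr}\,T,
\end{equation}
where $N$ is analytic. We shall solve (\ref{dust}) and (\ref{red}), and prove at the end that $H=0$.

\section{The solution up to the singularity}\label{s:3}

Quantities which belong to the given solution carry a superscript $\circ$. The neighborhood $\N$
will be shrunk when needed.

\begin{lemma}\label{l:chart}
There are analytic coordinates $(t,a,y)$ on $\N$, centered at $p_0$, with $Ua=0$, $Ut>0$ and
$\C=\{t=a=0\}$, and an analytic function
\begin{equation}\label{cusp}
x~=~X^\circ(t,a,y)~=~a^3-3ta+O(t^2+|t|a^2+a^4),
\end{equation}
such that $z=(t,x,y)$ are local harmonic coordinates where $\J\ne0$. In these coordinates,
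$g_{\alpha\beta}$, $\pa_\gamma g_{\alpha\beta}$, $v$, $w$ and $m>0$ are analytic functions of
$(t,a,y)$ on all of $\N$. Moreover
\begin{equation}\label{g0}
g^\circ=g_0(y)+O(|t|+|a|^3),\qquad
g_0=\Lambda^{-2}(y)(-dt^2+dx^2)+\gamma_{kl}(y)\,dy^kdy^l .
\end{equation}
\end{lemma}

\pf {\bf 1.} Let $\Sigma$ be the union of the world lines through $\C$. The coframe
$e:T_{p_0}\N\to\R^{1,3}$ maps $T_{p_0}\C$ onto a spacelike plane and $U$ to a timelike vector. Hence
it maps $T_{p_0}\Sigma$ isomorphically onto a timelike hyperplane. Choose coordinates
$(a,b^0,b^1,b^2)$ with $\Sigma=\{a=0\}$ and $Ua=0$. Let $n\in\R^{1,3}$ be the unit normal to the three
vectors $e(\pa_{b^i})$, and call $\varpi^l{}_k$ the connection forms.

Suppose that $\Box_g\vp=0$, and write $d\vp=\vp_ke^k$. The contractions of the Hessian $\vp_{kl}$
with $e(\pa_{b^i})$ are $\pa_{b^i}\vp_k-\varpi^l{}_k(\pa_{b^i})\vp_l$. Its remaining component, along
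$n\otimes n$, is determined by the vanishing of the trace. Thus $\vp_{kl}$ is a linear expression in
the $\vp_k$ and their $b$-derivatives, with analytic coefficients. With this expression inserted,
$$\pa_a\vp=\vp_ke^k(\pa_a),\qquad\pa_a\vp_k=\varpi^l{}_k(\pa_a)\vp_l+\vp_{kl}e^l(\pa_a)$$
is a Cauchy-Kovalevskaya system. We can solve it with any analytic values of $\vp$ and $n^k\vp_k$ on
$\Sigma$. Near the points of $\Sigma$ where $\J\ne0$, its solution is the usual analytic solution of
the wave equation. By analytic continuation, $d\vp=\vp_ke^k$ and $\Box_g\vp=0$ wherever $\J\ne0$. The
functions $\vp,\vp_k,\vp_{kl}$ are analytic on $\N$.

\step2 Choose four such solutions $t,x,y^1,y^2$ with the following data on $\C$. There $t=x=0$, and
$y$ is a coordinate system with gradients in $e(T\C)$. The gradients of $t,x$ are an orthonormal
basis of $e(T\C)^\perp$, that of $x$ is $\pm n$, and $Ut>0$. By Step 1, the inverse metric and the
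Christoffel symbols in these coordinates are analytic on $\N$. Moreover $(t,a,y)$ are coordinates on
$\N$, and $J^\circ\doteq X^\circ_a$ is a nonvanishing multiple of $\J$. We fix the sign of $x$ so that
this multiple is positive. Then $m^\circ$ is analytic and positive by {\bf (A1)}. On $\C$ one has
$dx=0$, and on $\{\J=0\}$ the field $K$ is parallel to $\pa_a$. Hence {\bf (A2)} gives
$$X^\circ=c_1(y)a^3-3c_2(y)ta+O(t^2+|t|a^2+a^4),\qquad c_1,c_2>0 .$$

\step3 Repeat the construction with the gradients of $t,x$ on $\C$ multiplied by
$\Lambda=c_2^3/c_1$, and multiply $a$ by a first integral of $U$ which equals $c_2$ on $\C$. The new
$t,x$ differ from $\Lambda t,\Lambda x$ by functions $\vp$ which vanish on $\C$ together with
$\pa_z\vp$. Since $\pa_a\vp=J^\circ\pa_x\vp$, such functions are $O(t^2+|t|a^2+a^4)$. This yields
(\ref{cusp}). The identity $\pa_ag^\circ=J^\circ(\pa_xg)^\circ$ yields (\ref{g0}). \qed

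\begin{lemma}\label{l:hor}
The future null geodesics normal to $\C$ sweep out a set $t=t^*(a,y)=|a|^3+O(a^4)$. Its image
consists of two null hypersurfaces $x=\psi_\pm(t,y)$, $t\ge0$, where $(\psi_\pm\mp t)/t^2$ is analytic
in $(t^{1/3},y)$. On $\N^-\doteq\{t<t^*\}$ one has $J^\circ\asymp a^2+|t|$. Near the origin, $z$ maps
$\N^-$ diffeomorphically onto the complement of the wedge
$$\W~\doteq~\{t\ge0,~\psi_-(t,y)\le x\le\psi_+(t,y)\}.$$
\end{lemma}

\pf Let $(1,c,c')$ be the coordinate velocity of such a geodesic, with $(c,c')=(\pm1,0)$ on $\C$.
Then $d(c,c')/dt$ is analytic in $(t,a,y,c,c')$, and
$dt/da=J^\circ/(c-X^\circ_t-c'\cdot X^\circ_y)$. With $a$ as independent variable, this is a regular
analytic ODE. Its solutions satisfy $t=\pm a^3+O(a^4)$ and $(c\mp1,c')=O(a^3)$. For $\pm a\ge0$ we
can express $a$ analytically in terms of $(t^{1/3},y)$, which gives $\psi_\pm$. The hypersurfaces
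are null by the Gauss lemma. The remaining claims follow from (\ref{cusp}). \qed

Our problem is to fill in $\W$, leaving the solution on $\N^-$ unchanged.

\begin{remark}\label{r:ex}{\rm
Let $\vp$ be a time function, so that $d\vp=\vp_ke^k$ with $(\vp_k)$ analytic and timelike, and
$U\vp>0$. Assume that $U\J<0$, and that the restriction of $\vp$ to $\{\J=0\}$ has a nondegenerate
minimum at $p_0$. Then $d(\vp+c\J)=0$ at $p_0$ for some $c>0$. Since $K\vp$ is an analytic multiple
of $\J$, at $p_0$ we get $K\J=0$ and $cK^2\J=K^2(\vp+c\J)>0$. The plane $T_{p_0}\C$ lies in
$\ker d\vp$ and does not contain $K$. Hence it is spacelike, and {\bf (A2)} holds.

Explicit examples are found among the analytic Lema\^itre-Tolman-Bondi and Szekeres metrics
\cite{Sz}; in general the latter have no symmetry. They have the form
$-dt^2+(\beta_a/\nu)^2da^2+\beta^2|dy|^2$ with $\beta,\nu>0$. For the obvious coframe, the only
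quotient by $\beta_a$ in the connection forms is $\beta_a/(\beta_a/\nu)=\nu$, so these forms are
analytic across $\beta_a=0$.}
\end{remark}

The next lemma is not used later. It shows that our assumptions hide no algebraic restriction on
the solution.

\begin{lemma}\label{l:open}
Let $\Sigma'\subset\N$ be an analytic hypersurface through $p_0$, transversal to $U$ and $K$. Its
image is a timelike hypersurface with unit conormal $n$, on which $g,\pa g,U$ and the flux
$\rho\,n(U)$ are analytic. Consider any analytic data of this kind which satisfy $g(U,U)=-1$, $H=0$
and the Einstein constraints. If they are close enough to the given data on a fixed complex
neighborhood, they generate a solution satisfying {\bf (A1)-(A2)} at a point near $p_0$.
\end{lemma}

\pf Use as coordinates the proper time $\varsigma$ from $\Sigma'$, and coordinates $b$ on $\Sigma'$
transported by $U$. Let $n$ be the unit conormal to the level surfaces of $\varsigma$. Then $n(U)$ is
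a nonvanishing multiple of $\J$. As in Lemma~\ref{l:chart}, equation (\ref{red}) expresses $\pa^2g$
analytically through $(z,U,g,\pa g)$ and their $b$-derivatives, except for a multiple of
$\rho\,n\otimes n$. In $\pa_\varsigma(\pa g)=U\cdot\pa^2g$ the density thus enters only through
$\rho\,n(U)$. By conservation of mass, this flux times the area element of the level surfaces is
independent of $\varsigma$. Hence $(z,U,g,\pa g)$ satisfies a regular Cauchy-Kovalevskaya system,
whose solution depends continuously on the data. Near points of $\Sigma'$ where $n(U)\ne0$ it is the
classical analytic solution of (\ref{ED}). By analytic continuation it solves (\ref{ED}) wherever
$\J\neq0$. Orthonormalizing the $dz^\alpha$ we obtain {\bf (A1)}. Finally {\bf (A2)} persists,
because $d\J$ and $d(K\J)$ are independent. \qed

\subsection{A first order system}

For $t>0$ define $\tilde x$ by
\begin{equation}\label{str}
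x~=~{\psi_+-\psi_-\over 2t}\,\tilde x+{\psi_++\psi_-\over2}\,.
\end{equation}
The wedge becomes $|\tilde x|\le t$. The Jacobian matrix of this change of variables is analytic in
$(t^{1/3},\tilde x,y)$, and equals the identity modulo $t$ and $\tilde x$. Its derivatives are affine in
$\tilde x/t$, with coefficients analytic in $(t^{1/3},\tilde x,y)$. In particular they are bounded on
$\W$. Until Step 7 of the final proof we use these coordinates, also in (\ref{dust})-(\ref{T}), and
drop the tilde. The ten {\it harmonic} components $h\doteq(g_{\alpha\beta})$ are treated as scalars.

Set $L_\pm=\pa_t\pm\pa_x$ and $W=(h,R,P_+,P_-)$, where $R=\pa_yh$ and $P_\pm=L_\mp h$. Solving
(\ref{red}) for $L_+L_-h$ we obtain
\begin{equation}\label{sys}
\left\{\begin{array}{l}
L_-h=P_+\,,\qquad L_-R=\pa_yP_+\,,\\[2mm]
\displaystyle L_+P_+=L_-P_-=E_+L_-P_++E_-L_+P_-+B\,\pa_yW+Q+\sum_{\rm streams}{M\over|X_a|}\,.
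\end{array}\right.
\end{equation}
We shall use the following facts, which follow from Lemmas \ref{l:chart} and \ref{l:hor}.
\begin{itemize}
\item[(F1)] $E_\pm$ and $B$ are analytic in $(t^{1/3},x,y,h)$, and $M$ is analytic in
$(t^{1/3},x,y,h,v,w,m)$. The functions $Q$ and $F$ are affine in $x/t$, with coefficients analytic in
$(t^{1/3},x,y,W)$ and $(t^{1/3},x,y,W,v,w)$ respectively.
\item[(F2)] $E_\pm$ is a multiple of the squared length of $d(t\mp x)$. Hence it lies in the ideal
generated by $t$, $x$, $h-g_0(y)$, and for the given solution it vanishes on $x=\pm t$.
\item[(F3)] $X^\circ,v^\circ,w^\circ,m^\circ,W^\circ$ are analytic in $(t^{1/3},a,y)$, and
$\pa_tW^\circ$ is a polynomial in $a^3/t$ with coefficients of the same kind. One has
$h^\circ=g_0+O(|t|+|a|^3)$ and $X^\circ=a^3-3ta+t^2c_1+ta^2c_2+a^4c_3$, with $c_1,c_2$ analytic in
$(t^{1/3},a,y)$ and $c_3$ analytic in $(a,y)$.
\item[(F4)] By analytic continuation, the given solution satisfies (\ref{dust}) and (\ref{sys}) for
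all small $(t^{1/3},a,y)$ with $tJ^\circ\ne0$, if the sum is replaced by the single term $M/J^\circ$.
\end{itemize}

\section{Unfolding the cusp}\label{s:4}

We begin by parameterizing the wedge for the model flow $x=a^3-3ta$. For $|\theta|<2$, let
$$(\lambda,\chi,\mu)~\doteq~\left\{\begin{array}{ll}
(1,~3\theta-\theta^3,~1-\theta^2)&\hbox{if }|\theta|\le1\quad\hbox{(inner region)},\\[1mm]
(2-|\theta|,~2\,{\rm sign}\,\theta,~1)&\hbox{if }|\theta|>1\quad\hbox{(outer region)},
\end{array}\right.$$
\begin{equation}\label{model}
q=s^2-s^3|\chi|,\qquad\omega=\lambda q,\qquad\bar t=\omega+s^3|\chi|,\qquad\bar x=s^3\chi,
\qquad\bar u_\pm=\bar t\mp\bar x .
\end{equation}
The caustics are $\theta=\pm1$, and the null boundaries are $\theta=\pm2$. In the inner region
$\bar t=s^2$, and $\bar u_\pm=\omega$ for $\pm\theta\ge0$. The model labels are $sA_i(\theta)$, where
$A_-\le A_0\le A_+$ solve $A^3-3\lambda A=\chi$. They are defined on the three {\it sheets}
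$\theta\in\,]-2,1]$, $[-1,1]$ and $[-1,2[\,$, respectively. In the inner region,
$$A_0=-\theta,\qquad A_\pm=\tfrac12\bigl(\theta\pm\sqrt{12-3\theta^2}\bigr).$$
The sheets $0$ and $\pm$ merge at $\theta=\mp1$. The part $|\theta|<1/2$ of sheet $0$ will be called
the {\it central strip}.

Write $Z=s\pa_s$, $D=(Z,\pa_y)$ and $\{f,\vp\}=f_\theta\,Z\vp-\vp_\theta\,Zf$. Then
$\bar\Delta\doteq\{\bar x,\bar t\}$ equals $6\mu s^5$ in the inner region and $6s^3q$ in the outer one.
Moreover
\begin{equation}\label{mui}
\{sA_i,\lambda s^2\}=s^3\mu_i\,,\qquad\mu_i\doteq2\lambda A_i'-\lambda'A_i\,,\qquad
(A_i^2-\lambda)\,\mu_i=2\mu .
\end{equation}
Thus $\mu_0=-2$, while $\mu_\pm\asymp1\mp\theta$ in the inner region and $\mu_\pm\asymp1$ in the
outer one.

We now let $s$ and $y$ be complex, keeping $\theta$ real. Define
$$\tau\doteq|\omega|+|\bar x|,\qquad\delta\doteq r-|\arg q|-|y|-(\tau/\ve)^{1/16},$$
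$$\D\doteq\bigl\{(s,\theta,y)\,;~0<|s|<1/10,~|\arg s|<1,~|\theta|<2,~\delta>0\bigr\}.$$
Here $r>0$ is small and fixed, and $\ve>0$ is small depending on $r$. Constants $C,c$ never depend
on $\ve$. On $\D$ one has $\arg q=(2+O(|s|))\arg s$, $|\bar t|\asymp\tau<\ve$, and
$c|s|^3\le\tau\le C|s|^2$.

From each point $(s,\theta,y)\in\D$ we draw the following {\it backward paths}
$\theta'\mapsto(S,\theta',y)$.
\begin{itemize}
\item[(a)] {\it Light rays:} $\bar u_\pm$ is constant, and $\theta'$ moves to $\mp2$.
\item[(b)] {\it Dust lines:} $SA_i(\theta')$ is constant. On sheet $\pm$, $\theta'$ moves to $\pm2$. On
sheet $0$, with $\theta\ne0$, $|\theta'|$ increases to $1$, and the path then continues on the sheet
which merges there. We set $d\ell=|\mu_i/A_i|\,|d\theta'|$.
\item[(c)] {\it Segments:} $S=s$, and $|\theta'|$ increases.
\end{itemize}

\begin{lemma}\label{l:paths}
Along these paths $\delta$ is nondecreasing, so they remain in $\D$. The function $S$ is holomorphic
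in $s$, with $|Z\log S|+|Z^2\log S|\le C$. Along light rays $|\omega|$ is nonincreasing, and
\begin{equation}\label{ga}
|d\bar x|\le C\bigl|d|\bar x|\bigr|,\qquad\tau^{-7/8}|d\bar x|\le C\ve^{1/8}\,d\delta .
\end{equation}
Along dust lines $\lambda$ is nonincreasing, $|S|\le C|s|$, and $|S|^{1/8}d\ell\le C\,d\delta$.
\end{lemma}

\pf {\bf 1.} Consider a light ray. By symmetry it suffices to treat its part with $\theta'>0$. One
has $d\bar x/d\theta'=\bar\Delta/Z\bar u_\pm$. This number has argument $O(r)$, and so do $\bar x$ and
$\omega$. If $\bar u_+=\omega$ is constant, then $\arg q$ is constant and
$d|\bar x|=-(1+O(r))|d\bar x|$. If $\bar u_-=\omega+2\bar x$ is constant, then $\theta'$ increases,
$d|\bar x|=(1+O(r))|d\bar x|$ and $d|\omega|=-(2+O(r))|d\bar x|$. In this second case
$${d\log q\over d\theta'}={-4S\chi'\over(2+3S\chi)(1-S\chi)}\quad\hbox{if }\theta'<1,\qquad
{d\log q\over d\theta'}=\Bigl(\lambda+{6S\over1-3S}\Bigr)^{-1}\quad\hbox{if }\theta'>1 .$$
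Both imaginary parts have the sign opposite to $\arg S$. In all cases, therefore, $|\arg q|$ does not
increase and $-d\tau\ge|d\bar x|/2$. Hence $d\delta\ge c\,\ve^{-1/16}\tau^{-15/16}|d\bar x|$, which
gives (\ref{ga}). Since $\bar u_\pm\ne0$ is conserved, $S$ cannot reach $0$. Finally
$Z\log S=(Z\bar u_\pm)(s,\theta)/(Z\bar u_\pm)(S,\theta')$, where $|Z\bar u_\pm|\asymp|\bar u_\pm|$
and $|Z^2\bar u_\pm|\le C|\bar u_\pm|$.

\step2 On a dust line $S=sA_i(\theta)/A_{i'}(\theta')$, where $i'$ is the current sheet. Thus
$\arg S$ is constant and $|S|\le C|s|$. By (\ref{mui}), the differentials $d\log S$, $d\chi$,
$d\lambda$ are $O(d\ell)$, and $d(\lambda|S|^2)=-|S|^2d\ell$. Hence
$d\tau=-|S|^2(1+O(|S|))\,d\ell$ and $|d\arg q|\le C|S|\,d\ell$. Using $\tau\le C|S|^2$ we obtain
$d\delta\ge(c|S|^{1/8}-C|S|)\,d\ell$, and the claim follows because $|S|\le C\ve^{1/3}$.

\step3 On an outer segment, $q$ and $\bar x$ are constant and $\lambda$ decreases. On an inner
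segment $b=|\chi|$ increases, and $\tau=|s|^2(|1-bs|+b|s|)$. We compute
$$\pa_b|\arg q|=-{|{\rm Im}\,s|\over|1-bs|^2}\,,\qquad
\pa_b\tau=|s|^3\Bigl(1-\cos\arg{s\over1-bs}\Bigr).$$
Therefore $\pa_b\delta\ge|s|\,\bigl(\frac12|\arg s|-C|\arg s|^2\bigr)\ge0$, if $r$ is small. \qed

All functions below are holomorphic in $(s,y)$, and continuous away from $\theta=0,\pm1$.
Derivatives in $\theta$ are taken away from these three values. Define Banach spaces
$\X\subset\X'$ by
$$\|f\|_{\X'}=\sup_\D\delta^{1/2}|f|,\qquad\qquad\|f\|_\X=\sup_\D|f|+\|Df\|_{\X'}\,.$$
For a weight $\vp$, the space $\vp\X$ has the norm $\|f/\vp\|_\X$. We use the same notation on parts
of $\D$. For triples $f=(f_-,f_0,f_+)$ of functions on the three sheets, we also define
\begin{itemize}
\item $\Y$: each $f_i$ is continuous, and $f_i,\,Df_i,\,\mu_i^{-1}\pa_\theta f_i\in\X$;
\item $\X_c$: $f\in\X$, and on the central strip $f_0$ is continuous with $\pa_\theta f_0\in\X'$.
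\end{itemize}
With their natural norms, $\X,\Y,\X_c$ are Banach algebras, stable under composition with analytic
functions. {\it From now on, a statement such as $f\in\vp\X$ includes a bound independent of
$\ve$.} For example $\bar t^{1/3}$, $s^3/\bar t$, $\omega/\bar t$ and $\bar u_\pm/Z\bar u_\pm$ lie in
$\X$.

The function $\delta$ is uniformly Lipschitz in $(\log s,y)$. Cauchy's estimate thus gives
$|Df|\le C\delta^{-3/2}\|f\|_{\X'}$. Consider an integral $I=\int\sk\,f(S,\theta',y)\,d\theta'$ along a
backward path, with a holomorphic kernel $\sk(s,\theta,\theta')$ such that
$|Z\sk|+|Z^2\sk|\le C|\sk|$. Differentiating under the integral sign and using Lemma~\ref{l:paths},
we find
\begin{eqnarray}
\textstyle\int|\sk|\,|d\theta'|\le\kappa&\Longrightarrow&\|I\|_\X\le C\kappa\|f\|_\X\,,\label{I1}\\[1mm]
|\sk|\,|d\theta'|\le\kappa\,d\delta&\Longrightarrow&\|I\|_\X\le C\kappa\|f\|_{\X'}\,,\quad
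\|DI\|_\X\le C\kappa\|f\|_\X\,.\label{I2}
\end{eqnarray}
For (\ref{I2}) one uses $\int_0^r\delta^{-1/2}d\delta\le2$ and
$\int_{\delta_0}^r\delta^{-3/2}d\delta\le2\delta_0^{-1/2}$.

\begin{lemma}\label{l:light}
Let $\G\doteq\omega s^{9/4}\X+\omega\bar\Delta\,\bar t^{-7/8}\X'$, with the usual norm of a sum. For
$\sG\in\G$, the integral $f=\int_{\mp2}^\theta(\sG/Z\bar u_\pm)\,d\theta'$ along light rays is a
continuous solution of $\{f,\bar u_\pm\}=\sG$, with $\|f\|_{\omega\X}\le C\|\sG\|_\G$.
\end{lemma}

\pf Along a ray, $df/d\theta'=\{f,\bar u_\pm\}/Z\bar u_\pm$ and
$d\theta'/Z\bar u_\pm=d\bar x/\bar\Delta$. The ratio $\omega(S,\theta')/\omega(s,\theta)$ has modulus at
most one. For the second summand of $\G$, apply (\ref{I2}) and (\ref{ga}). For the first one, apply
(\ref{I1}). Indeed $|S^{9/4}/Z\bar u_\pm|\le C$ in the inner region, while each outer region, where
$|\bar x|=2|S|^3$, contributes at most $C\int|S|^{-3/4}\,\bigl|d|S|\bigr|\le C$. \qed

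The model for $\V$ on sheet $i$ is
$\bar\V f\doteq\{sA_i,f\}/(s^3\mu_i)=(A_i'Zf-A_if_\theta)/(s^2\mu_i)$.

\begin{lemma}\label{l:dust}
Let $k>1$ and $\sg\in\lambda s^{k-15/8}\X_c$. The integral $f=\int S^2\sg\,d\ell$ along dust lines
solves $\bar\V f=\sg$. It is continuous on each sheet, and its values agree where two sheets merge.
Moreover
\begin{equation}\label{de}
f,~Df,~\mu_i^{-1}f_\theta~\in~\lambda s^k\X,
\end{equation}
and on the central strip $f,Df,\theta f_\theta\in s^k\X_c$. Outside the central strip, $f$ does not
depend on the values of $\sg$ in the strip.
\end{lemma}

\pf The bounds on $f$ and $Df$ follow from (\ref{I2}) and Lemma~\ref{l:paths}. Outside the central
strip $|A_i|\ge c$ and $|A_i'|\le C|\mu_i|$, so the equation gives the bound on $f_\theta$. On sheet
$0$, for $0<\theta<1/2$, we have (omitting $y$)
$$f(s,\theta)=f(2\theta s,\tfrac12)+2s^2\int_{2\theta}^1\sg(bs,\theta/b)\,b\,db,$$
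$$f_\theta=\theta^{-1}(Zf)(2\theta s,\tfrac12)-8\theta s^2\sg(2\theta s,\tfrac12)
+2s^2\int_{2\theta}^1\sg_\theta(bs,\theta/b)\,db .$$
The first two terms of $f_\theta$ lie in $\theta^{k-1}s^k\X$. The last one equals
$s^k\int b^{k-1}S^{1/8}\,(S^{15/8-k}\sg_\theta)\,d\ell$ with $S=bs$, so it lies in $s^k\X$ by (\ref{I2}).
The case $\theta<0$ is the same. From both sides, $f\to2s^2\int_0^1\sg(bs,0)\,b\,db$ as $\theta\to0$.
Finally $\pa_\theta Df\in s^k\X'$ and $\theta f_\theta=Zf-2s^2\sg$, which gives the bounds in
$s^k\X_c$. \qed

\subsection{Constructing the three labels}

The caustics of the true flow are free boundaries. Let its position be $X^\circ+\xi$. We now perturb
$\bar x$ and the labels $sA_i$, so that the caustics stay at $\theta=\pm1$. Two labels merge there,
and solving for them would cost a derivative of $\xi$. To avoid this loss we use a separate unknown
$j$, which will later be identified with $\xi_a$.

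Fix a smooth cutoff $\zeta(\theta)$, equal to $1$ near $\pm1$ and supported in
$3/4\le|\theta|\le5/4$. Given labels $a_i$, on the two sheets which merge at $\theta=\pm1$ we set, for
$0\le\pm\theta\le1$,
\begin{equation}\label{hat}
\hat\xi_i\doteq(1-\zeta)\xi_i+\zeta\Bigl(\xi_i\big|_{\theta=\pm1}
+\int_{\pm1}^\theta j_i\,\pa_\theta a_i\,d\theta'\Bigr),
\end{equation}
integrating along segments. Everywhere else we set $\hat\xi_i\doteq\xi_i$.

We shall use the following consequence of Cauchy's estimate. {\it A holomorphic map from the unit
ball of a Banach space into the ball of radius $1/8$ is a contraction on the ball of radius $1/2$.}
Its fixed point depends holomorphically on parameters.

\begin{lemma}\label{l:lab}
Let $\xi\in s^{7/2}\Y$, and let $j\in s^{5/2}\Y$ be defined outside the central strip. Assume that the
values of each agree where two sheets merge. For $\ve$ small, there are continuous functions
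$x=\bar x+\eta$ and $a_i$, depending holomorphically on $(\xi,j)$, such that
\begin{equation}\label{same}
X^\circ(\bar t,a_i,y)+\hat\xi_i~=~x\qquad\hbox{on each sheet},
\end{equation}
\begin{equation}\label{le}
a_i-sA_i\in s^{3/2}\Y,\qquad\hat\xi\in s^{7/2}\Y,\qquad
\eta,~D\eta,~\mu^{-1}\eta_\theta\in s^{7/2}\X .
\end{equation}
Moreover $\eta=0$ for $|\theta|\ge5/4$, $a_\pm=a_0$ at $\theta=\mp1$, and
$a_0=-\theta\,\sigma_\pm(s,y)$ for $\pm\theta\ge0$, for some functions $\sigma_\pm$.
\end{lemma}

\pf {\bf 1.} Consider two merging sheets, with $0\le\pm\theta\le1$. By (\ref{I1}), a function in $\Y$
which vanishes at $\theta=\pm1$ lies in $(1\mp\theta)\X$. Moreover, if $f,\vp\in\Y$ then
$\int_{\pm1}^\theta f\vp_\theta\,d\theta'\in\Y$, because
\begin{equation}\label{ibp}
D\int_{\pm1}^\theta f\vp_\theta\,d\theta'=\bigl[f\,D\vp\bigr]_{\pm1}^\theta
+\int_{\pm1}^\theta(\vp_\theta\,Df-f_\theta\,D\vp)\,d\theta' .
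\end{equation}

\step2 Define $\sigma_\pm$ by $J^\circ(s^2,\mp\sigma_\pm,y)+j_0|_{\theta=\pm1}=0$. For
$\sigma_\pm=s(1+b)$, by (F3) this reads $6b+3b^2=O(s^{1/2})$. A contraction in $\Y$ gives
$\sigma_\pm-s\in s^{3/2}\Y$. Since segments remain in $\D$, we can define $a_0=-\theta\sigma_\pm$ for
$0\le\pm\theta\le1$. In the inner region we define $x$ by (\ref{same}) with $i=0$. By Step 1,
$\eta\in s^{7/2}\Y$ on sheet $0$.

Where $\zeta=1$, one has $x_\theta=-\sigma_\pm J_0$ with $J_0=J^\circ(s^2,a_0,y)+j_0$. The function
$J_0+3\mu s^2$ lies in $s^{5/2}\Y$ and vanishes at $\theta=\pm1$, so it lies in $\mu s^{5/2}\X$. Since
$\bar x_\theta=3\mu s^3$, we get $\eta_\theta\in\mu s^{7/2}\X$.

For $\pm\theta>1$ we set $\eta(s,\theta,y)=\zeta(\theta)\,\eta(s^*,\pm1,y)$, where
$\omega(s^*,\pm1)=\omega(s,\theta)$. The point $(s^*,\pm1,y)$ lies on a backward light ray. On the
support of $\zeta$, both $s^*/s$ and $\pa_\theta\log s^*$ are in $\X$. This proves the bounds on $\eta$.

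\step3 By symmetry it remains to construct $a_+=s(A_++b)$. For $\theta\ge0$, equation (\ref{same})
reads $3(A_+^2-\lambda)b+3A_+b^2+b^3=O(s^{1/2})$ in the algebra $\Y$ on sheet $+$. Here we use
$\mu\le C\mu_+$. As $A_+^2-\lambda\ge c$, a contraction gives $b\in s^{1/2}\Y$.

For $-1\le\theta\le0$ we subtract the equation for $a_0$ and remove the trivial root. This yields
\begin{equation}\label{dd}
{X^\circ(s^2,a_+,y)-X^\circ(s^2,a_0,y)\over a_+-a_0}+{\hat\xi_+-\hat\xi_0\over a_+-a_0}~=~0 .
\end{equation}
Write $a_0=s(A_0+b_0)$. Let $b-b_0$ range over the functions in the unit ball of $s^{1/4}\Y$ which
vanish at $\theta=-1$. Then $a_+-a_0$ is $(1+\theta)s$ times an invertible element of $\X$. By (F3), the
first quotient in (\ref{dd}) equals $s^2\sqrt{12-3\theta^2}\,b$ modulo $s^{5/2}\Y$.

We claim that the second quotient lies in $s^{5/2}\Y$. It suffices to check this near $\theta=-1$,
where it equals
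$$j^*+{I\over a_+-a_0}\,,\qquad
I=\int_{-1}^\theta\bigl[(j_+-j^*)\pa_\theta a_+-(j_0-j^*)\pa_\theta a_0\bigr]d\theta',\qquad
j^*=j_0|_{\theta=-1}\,.$$
By Step 1, $I\in(1+\theta)^2s^{7/2}\X$, while $I_\theta$ and $DI$ lie in $(1+\theta)s^{7/2}\X$. The
quotient rule proves the claim.

Solving (\ref{dd}) for its linear term we obtain a holomorphic map $b\mapsto b^{new}\in s^{1/2}\Y$. It
preserves the condition $b=b_0$ at $\theta=-1$, where (\ref{dd}) reduces to $J_0=0$. The norm of
$b^{new}-b_0$ in $s^{1/4}\Y$ is $O(\ve^{1/12})$, so a fixed point exists. At $\theta=0$ the two
constructions give the same simple root. \qed

\section{Local construction of the three-stream solution}\label{s:5}

\begin{theorem}\label{t:main}
Let a solution of (\ref{ED}) satisfy {\bf (A1)-(A2)}, and let $(t,x,y)$ be the harmonic coordinates of
Lemma~\ref{l:chart}. Then on a full neighborhood of the origin there is a multi-stream solution of
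the Einstein equations with the following properties.
\begin{itemize}
\item[(i)] It coincides with the given solution outside the wedge $\W$, and the coordinates remain
harmonic.
\item[(ii)] There are two caustics $x=\phi_\pm(t,y)=\pm2t^{3/2}+O(t^{7/4})$, analytic and timelike for
$t>0$. Exactly three streams are present between them, and one stream outside. On each caustic two
streams merge, and are tangent to it.
\item[(iii)] One has $|\pa^2g|\le C\rho_{tot}$, and $g\in C^{1,1/3}\cap W^{2,p}$ for every $p<2$.
\end{itemize}
\end{theorem}

\pf In Steps 1--4 we solve the equations in the variables $(s,\theta,y)$. In Steps 5--7 we return to
spacetime and prove the regularity. In Step 8 we show that $H=0$.

\step1 The unknowns will be the source terms in Lemmas \ref{l:light} and \ref{l:dust}. Let $\sG\in\G$
have as many components as $W$. Let $f\in\omega\X$ be the solution of $\bar\cP f=\sG$ given by
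Lemma~\ref{l:light}, where $\bar\cP$ acts as $\{\cdot\,,\bar u_+\}$ on the components $P_+$ and as
$-\{\cdot\,,\bar u_-\}$ on all others. Let $\sg\in\lambda s^{k-15/8}\X_c$, and let $\Xi$ be the solution
of $\bar\V\Xi=\sg$ given by Lemma~\ref{l:dust}. Its components and their exponents are
$$\Xi=(\xi,\,j,\,\check v,\,\check w,\,\check m),\qquad
k=\bigl(\tfrac72,\tfrac52,\tfrac74,\tfrac74,\tfrac74\bigr).$$
The component $j$ and its source are defined only outside the central strip. We take $(\sG,\sg)$ in
the unit ball, and construct $x,a_i$ by Lemma~\ref{l:lab}.

For a function $\vp^\circ$ of $(t,a,y)$ write $\vp_i^\circ\doteq\vp^\circ(\bar t,a_i,y)$. With the signs
$\kappa_\pm=1$, $\kappa_0=-1$, define
\begin{equation}\label{ans}
W~\doteq~\sum_i\kappa_iW_i^\circ+f,\qquad\qquad
(v,w,m)_i~\doteq~(v^\circ,w^\circ,m^\circ)_i+(\check v,\check w,\check m)_i\,.
\end{equation}
Sums run over the sheets present at $\theta$, so $\sum\kappa_i=1$. The function $W$ is continuous
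across $\theta=\pm1$, because the terms of the merging sheets cancel there. In the outer region there
is one sheet and $\hat\xi=\xi$, while in the inner region $\lambda=1$. Hence (F3), (\ref{de}) and
(\ref{le}) give
\begin{equation}\label{df}
\begin{array}{c}
x-X_i^\circ=\hat\xi_i\,,\qquad\hat\xi_i,~D\hat\xi_i,~\pa_\theta\hat\xi_i\in\lambda s^{7/2}\X,\qquad
W-W_i^\circ\in\lambda s\X,\qquad h-h_i^\circ\in\lambda s^2\X,\\[2mm]
h-g_0\in\bar t\,\X,\qquad ZW_i^\circ,~\pa_\theta W_i^\circ\in s\X,\qquad\pa_yW_i^\circ\in\X,
\end{array}
\end{equation}
\begin{equation}\label{jac}
\Delta\doteq\{x,\bar t\}\in\bar\Delta\,(1+s^{1/2}\X),\qquad\qquad
\{a_i,\bar t\}\in s^3\mu_i\,(1+s^{1/2}\X).
\end{equation}

\step2 We first write the equations for the dust. On sheet $i$, the derivatives with respect to
$(t,a,y)$ are represented by
$$\pa^L_t\vp={\{a_i,\vp\}\over\{a_i,\bar t\}}\,,\qquad
\pa_a\vp={\{\vp,\bar t\}\over\{a_i,\bar t\}}\,,\qquad\pa_y^L=\pa_y-(\pa_ya_i)\,\pa_a\,,$$
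and $\V=\pa_t^L+w\cdot\pa_y^L$. Subtract from (\ref{dust}) the same equations for the given solution.
We obtain
\begin{equation}\label{dd2}
\left\{\begin{array}{rl}
\V\xi&=~\check v-\check w\cdot X^\circ_y\,,\\[1mm]
\V j&=~\pa_a\check v-\pa_a\check w\cdot(X_y^\circ+\pa_y^L\xi)-w_a^\circ\cdot\pa_y^L\xi
-\check w\cdot J_y^\circ\,,\\[1mm]
\V(\check v,\check w)&=~F-F^\circ-\check w\cdot(v^\circ,w^\circ)_y\,,\\[1mm]
\V\check m&=~-m\,\pa_y^L\!\cdot\check w-\check m\,{\rm div}_yw^\circ-\check w\cdot m_y^\circ\,.
\end{array}\right.
\end{equation}
The second equation is the formal $a$-derivative of the first. Here $F$ is evaluated at
$(\bar t,x,y,W,v_i,w_i)$. Quantities with a superscript $\circ$ are differentiated first, and then
evaluated at $(\bar t,a_i,y)$. Calling $\Phi$ the right hand side, we define
$$\sg^{new}~\doteq~\Phi-(\V-\bar\V)\Xi .$$

By (\ref{le}) and (\ref{jac}), the operators $\pa_a$, $\pa_y^L$ and $\V-\bar\V$ are combinations of $D$
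and $\mu_i^{-1}\pa_\theta$, with coefficients in $s^{-1}\X$, $\X$ and $s^{-3/2}\X$ respectively. By
(F1) and (\ref{df}) we have $F-F^\circ\in\lambda s^{1/2}\X$, the largest contribution being that of
$\hat\xi/\bar t$. Using (\ref{de}), the four lines of $\Phi$ lie in $\lambda s^{7/4}\X$,
$\lambda s^{3/4}\X$, $\lambda s^{1/2}\X$ and $\lambda s^{7/4}\X$. Therefore
$\sg^{new}\in\lambda s^{k-7/4}\X$.

On the central strip the equation for $j$ is absent, so $\pa_a$ does not occur by itself. With
$\sigma=\sigma_\pm$ we have there
$$\pa_t^L={1\over2s^2}\Bigl(Z-{Z\sigma\over\sigma}\,\theta\pa_\theta\Bigr),\qquad
\pa_y^L=\pa_y-{\pa_y\sigma\over\sigma}\,\theta\pa_\theta\,.$$
The coefficients are independent of $\theta$ on each side. Their jumps at $\theta=0$ multiply
$\theta\,\Xi_\theta$, which vanishes there. Moreover $W$ is continuous, and $\bar\cP f=\sG$ gives
$f_\theta\in s^2\X'$. By the last bounds in Lemma~\ref{l:dust}, the previous estimates thus hold in
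$\X_c$ as well. Since $|s|\le C\ve^{1/3}$, we conclude that
\begin{equation}\label{e1}
\|\sg^{new}\|_{\lambda s^{k-15/8}\X_c}~\le~C\ve^{1/24}.
\end{equation}

\step3 Next we write the equations for $W$. The derivatives with respect to $(t,x,y)$ are
represented by
\begin{equation}\label{eul}
\Delta\,L_\pm\vp=\pm\{\vp,\bar t\mp x\},\qquad\qquad
\Delta\,\pa_y^E\vp=\Delta\,\pa_y\vp-(\pa_yx)\{\vp,\bar t\}.
\end{equation}
We multiply (\ref{sys}) by $\Delta$, and replace $\Delta/|X_a|$ on sheet $i$ by
$\kappa_i\{a_i,\bar t\}$. This replacement is justified in Step 5. Moving all derivatives to the left,
we get
\begin{equation}\label{PW}
\cP(x,h)\,W~=~\Delta\,{\bf Q}+\sum_i\kappa_i\{a_i,\bar t\}\,{\bf M}_i\,,
\end{equation}
where ${\bf Q}=(P_+,0,Q,Q)$ and ${\bf M}=(0,0,M,M)$. The linear operator $\cP(x,h)$ is built from
(\ref{eul}) and $E_\pm,B$. It involves no division by $\Delta$. By (F4) and the chain rule, on each
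sheet
$$\cP(X_i^\circ,h_i^\circ)\,W_i^\circ~=~\{X_i^\circ,\bar t\}\,{\bf Q}_i^\circ
+\{a_i,\bar t\}\,{\bf M}_i^\circ\,.$$
Hence (\ref{PW}) is equivalent to $\cP(x,h)f={\cal R}$, with
$${\cal R}=\sum_i\kappa_i\Bigl[\bigl(\cP(X_i^\circ,h_i^\circ)-\cP(x,h)\bigr)W_i^\circ
+\Delta{\bf Q}-\{X_i^\circ,\bar t\}{\bf Q}_i^\circ
+\{a_i,\bar t\}({\bf M}_i-{\bf M}_i^\circ)\Bigr].$$
We estimate these terms by (F1) and (\ref{df}). Replacing $x$ with $X_i^\circ$ in (\ref{eul}) produces
errors in $\lambda s^{9/2}\X$, the largest being $\{W_i^\circ,\hat\xi_i\}$. The coefficients $E_\pm,B$
change by elements of $\lambda s^2\X$, and they multiply elements of $s^3\X$. The terms with
${\bf Q}$ give an element of $\lambda s^{11/2}\X$, and those with ${\bf M}$ an element of
$\lambda s^{19/4}\X$. Thus ${\cal R}\in\lambda s^{9/2}\X=\omega s^{5/2}\X$, and
\begin{equation}\label{e2}
\|{\cal R}\|_\G~\le~C\ve^{1/12}.
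\end{equation}

\step4 Define $\sG^{new}\doteq{\cal R}-(\cP(x,h)-\bar\cP)f$. We claim that
\begin{equation}\label{e3}
\|(\cP(x,h)-\bar\cP)f\|_\G~\le~C\ve^{1/8}.
\end{equation}
Let $\vp$ be a component of $f$, and let $\bar u$ be the one of $\bar u_\pm$ for which
$\{\vp,\bar u\}\in\G$. For any function $b$ one has
\begin{equation}\label{br}
\{\vp,b\}~=~{Zb\over Z\bar u}\,\{\vp,\bar u\}-{\{b,\bar u\}\over Z\bar u}\,Z\vp .
\end{equation}
Note that $\G$ is a module over $\X$ and that $D\vp\in\omega\X'$. There are three kinds of terms in
(\ref{e3}).

{\it Terms $\{\vp,\eta\}$.} On the support of $\eta$ one has $|Z\bar u|\asymp|\bar t|\asymp|s|^2$. By
(\ref{le}), $\{\eta,\bar u\}\in\mu s^{11/2}\X$. Hence (\ref{br}) gives
$\{\vp,\eta\}\in s^{3/2}\G+\omega\bar\Delta\,\bar t^{-3/4}\X'$.

{\it Terms $\Delta\,\pa^E_y\vp$.} Here $\Delta\,\pa_y\vp\in\omega\bar\Delta\X'$. Since
$\{\bar t,\bar u\}=\pm\bar\Delta$, we also have
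$(\pa_y\eta)\{\vp,\bar t\}\in s^{7/2}\G+\omega\bar\Delta\X'$.

{\it Terms $E_\pm\{\vp,\bar u_\mp\}$, with $\bar u=\bar u_\pm$.} We first show that
$E_\pm\in\bar u_\pm\X$. Take the upper sign. By (F2) and (\ref{df}) we have $E_+\in\bar t\X$, which is
enough for $\theta\le1$. For $\theta>1$, (\ref{df}) gives $E_+-E_+^\circ(\bar t,a_+,y)\in\omega\X$. By
(F2)-(F3), $E_+^\circ=tc_1+a^3c_2$ with $c_1,c_2$ analytic in $(t^{1/3},a,y)$. Therefore the
$\theta$-derivative of $E^\circ_+(\bar t,a_+,y)$ lies in $s^2\X$. As $\theta\to2$, (\ref{same}) becomes
$X^\circ(\bar t,a_+,y)=\bar t$, and $E_+^\circ\to0$ by (F2). Integrating along segments we get
$E_+^\circ\in\lambda s^2\X=\omega\X$, as required. Since $\{\bar u_-,\bar u_+\}=2\bar\Delta$, by
(\ref{br}) these terms lie in $\bar t\,\G+\omega\bar\Delta\X'$.

Recalling that $|s|^3+|\bar t|\le C\ve$, we obtain (\ref{e3}).

The map $(\sG,\sg)\mapsto(\sG^{new},\sg^{new})$ is holomorphic on the unit ball, being composed of
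bounded linear maps, products, analytic functions and the map of Lemma~\ref{l:lab}. By (\ref{e1}),
(\ref{e2}) and (\ref{e3}), for $\ve$ small it has a fixed point. We thus obtain a solution of
(\ref{dd2}) and (\ref{PW}). The construction commutes with complex conjugation, so this solution is
real for real $(s,y)$.

\step5 From now on $\ve$ is fixed, $s>0$, and $y$ is real, with $|y|<r/2$ and
$\bar t<\ve(r/4)^{16}$. Then $\delta\ge r/4$, so the elements of $\X'$ are bounded.

Fix $(t,y)$ and follow the curve $\bar t=t$, which is a graph over $\theta$. By (\ref{jac}), $x$
increases strictly from $-t$ to $t$. Hence $(\bar t,x,y)$ is a homeomorphism onto the open wedge, and a
$C^1$ diffeomorphism away from $\theta=0,\pm1$. Next, run through sheet $-$ with $\theta$ increasing,
sheet $0$ with $\theta$ decreasing, and sheet $+$ with $\theta$ increasing. By (\ref{jac}) the label
increases strictly, from its value on one null boundary to its value on the other. We can therefore
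regard $\Xi$ as a function of $(t,a,y)$ on $\{t>t^*\}$, and extend it by zero to $\{t\le t^*\}$. By
(\ref{de}) the extension is continuous. Its derivatives in $a$ and $y$ are bounded by Step 2, and its
derivative in $t$ is bounded by (\ref{dd2}). So $\xi,\check v,\check w,\check m$ are Lipschitz, and $j$ is
locally Lipschitz where defined.

Differentiate the first equation of (\ref{dd2}) with respect to $a$, and subtract the second. Outside
the central strip, the bounded function $\xi_a-j$ satisfies $\V(\xi_a-j)=0$ in distributions. As $w$
is Lipschitz, it is constant along almost every trajectory. On sheet $0$ one has
$\V\theta=-\theta(1+O(s^{1/2}))/(2s^2)$. Hence backward trajectories do not enter the strip, and they
reach $\N^-$, where $\xi_a=j=0$. We conclude that $j=\xi_a$.

Since $t,y$ are constant on inner segments, (\ref{hat}) now gives $\hat\xi=\xi$. Setting
$X=X^\circ+\xi$, by (\ref{same}) we have $X(\bar t,a_i,y)=x$ on all sheets. Thus (\ref{dd2}) implies
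(\ref{dust}), and the $a_i$ are precisely the labels of the streams through $(\bar t,x,y)$. By the
chain rule, (\ref{mui}) and (\ref{jac}),
\begin{equation}\label{Xa}
X_a={\Delta\over\{a_i,\bar t\}}=3s^2(A_i^2-\lambda)\bigl(1+O(s^{1/2})\bigr),\qquad\qquad
\rho_{tot}\asymp{1\over\mu s^2}\,.
\end{equation}
In particular $X_a$ has the sign $\kappa_i$, and $\kappa_i\{a_i,\bar t\}=\Delta/|X_a|$. Therefore
(\ref{sys}) holds away from $\theta=0,\pm1$.

\step6 By (\ref{br}) and the bound $|Z\bar u_\pm|\ge c\,\omega$, the brackets $\{f,\bar t\}$ and
$\{f,x\}$ are $O(s^3)$. By (\ref{df}) the same holds for $W_i^\circ$. From (\ref{eul}) it follows that
\begin{equation}\label{dW}
|\pa_{(t,x,y)}W|~\le~Cs^3/\Delta~\le~C\rho_{tot}\,.
\end{equation}
Since $f=O(\omega)$, the function $W$ joins continuously with the given solution along $x=\pm t$ and
along $\C$. Being continuous and piecewise $C^1$ with integrable gradient, it satisfies (\ref{sys}) in
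distributions for $t>0$. In particular
$$L_-(R-\pa_yh)=0,\qquad\qquad L_-(P_--L_+h)=0 .$$
Both expressions in parentheses vanish for $x>t$, and hence also in the wedge. Thus $h$ solves the
reduced equations (\ref{red}).

\step7 We return to the original coordinate $x$. The Jacobian matrix of (\ref{str}) is Lipschitz on
$\W$ and equals the identity on $\C$. Hence $g\in C^1$ on a full neighborhood of the origin, and
$X,v,w,m$ remain Lipschitz. The bound $|\pa^2g|\le C\rho_{tot}$ holds in $\W$ by (\ref{dW}), and outside
$\W$ by Lemma~\ref{l:chart}. The surfaces $\theta=\pm1$ are analytic graphs
$x=\phi_\pm(t,y)=\pm2t^{3/2}+O(t^{7/4})$.

Outside $\W$, by Lemma~\ref{l:hor} we have
$\int\rho^2dx\,dt\le C\int(a^2+|t|)^{-1}da\,dt<\infty$. In $\W$ the volume element is comparable to
$\mu s^4\,ds\,d\theta\,dy$. By (\ref{Xa}) we obtain $\rho_{tot}\in L^p$, and so $g\in W^{2,p}$, for all
$p<2$.

For $t\le0$ set $\phi_\pm=X^\circ(t,0,y)$, and call $d=\min_\pm|x-\phi_\pm(t,y)|$. In $\W$ one has
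$d\le C\mu^2s^3$, and outside $\W$ one has $d\le C(a^2+|t|)^{3/2}$. In both cases
$\rho_{tot}\le Cd^{-2/3}$. Hence the integral of $|\pa^2g|$ over any ball of radius $b$ is at most
$Cb^{3+1/3}$. By Morrey's lemma \cite[Theorem 7.19]{GT}, this growth bound implies
$\pa g\in C^{1/3}$.

In the inner region, regard $x$ and $a_i$ as functions of $(t,\theta,y)$. The level surfaces of
$\theta$ have the spacelike conormal $n=dx-x_t\,dt-x_y\cdot dy=dx+O(s)$. Differentiating
$x=X(t,a_i,y)$ and using $\V X=v$, we find
\begin{equation}\label{tan}
n(V_i)~=~-X_a\,(\pa_ta_i+w\cdot\pa_ya_i)~=~O(|X_a|/s).
\end{equation}
The merging streams are thus tangent to the caustics. This proves (ii) and (iii).

\step8 It remains to prove that $H=0$. This function is continuous, lies in $W^{1,1}$, and vanishes
outside $\W$. We claim that $|\pa H|\le Cs^{-2}$ in $\W$, which implies $\pa H\in L^2$. In the outer
region the claim follows from (\ref{dW}). In the inner region, the derivatives of $\pa g$ with
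respect to $(t,y)$ at fixed $\theta$ are $O(s^{-2})$. Hence
$$\pa_\gamma\pa_\nu g_{\alpha\beta}=n_\gamma n_\nu\,\pa_x^2g_{\alpha\beta}+O(s^{-2}),\qquad
n^\gamma n_\gamma\,\pa_x^2g_{\alpha\beta}
=-2\bigl(T_{\alpha\beta}-\tfrac12g_{\alpha\beta}{\rm tr}\,T\bigr)+O(s^{-2}),$$
where the second identity comes from (\ref{red}). Inserting these in the definition of $H$ we get
$$\pa_\alpha H_\beta~=~-{2n_\alpha\over n^\gamma n_\gamma}\,n^\nu T_{\nu\beta}+O(s^{-2}).$$
By (\ref{T}) and (\ref{tan}) one has $n^\nu T_{\nu\beta}=O(s^{-1})$. This proves the claim.

Since $g\in C^1\cap W^{2,1}$, the Einstein tensors of its mollifications converge in $L^1$, and their
Christoffel symbols converge uniformly. So the contracted Bianchi identity holds in the weak sense.
By (\ref{divT}) and (\ref{red}), the tensor
$$G_{\alpha\beta}-T_{\alpha\beta}~=~\pa_{(\alpha}H_{\beta)}
-\tfrac12g_{\alpha\beta}\,g^{\gamma\nu}\pa_\gamma H_\nu$$
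has zero divergence. This yields
$\pa_\gamma(g^{\gamma\nu}\pa_\nu H)+{\cal A}\,\pa H=0$, with ${\cal A}$ continuous. Thus $\pa H$ is an
$L^2$ solution of a linear homogeneous symmetric hyperbolic system, with $C^1$ principal coefficients
and bounded lower order terms. By Friedrichs' lemma \cite{F}, its mollifications solve the same system
up to errors which tend to zero in $L^2_{loc}$. The usual energy inequality on lens-shaped domains
therefore applies. As $H=0$ for $t<0$, we conclude that $H=0$ near the origin. Hence
$G_{\alpha\beta}=T_{\alpha\beta}$, and the proof is complete. \qed

\begin{remark}{\rm
In these coordinates the exponents in (iii) cannot be improved. At $t=0$, by (\ref{cusp}) and
(\ref{red}), $\pa_x^2g$ is asymptotic to a nonzero multiple of $|x|^{-2/3}$. Moreover the scalar
curvature equals $\rho_{tot}$, which by (\ref{Xa}) is not square integrable near the caustics.}
\end{remark}

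\end{document}
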